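\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\ee}{\mathsf e}
\newcommand{\dd}{\mathsf d}
\newcommand{\MM}{\mathsf M}
\newcommand{\NN}{\mathsf N}
\newcommand{\TT}{\mathsf T}
\newcommand{\euc}{\mathrm{euc}}
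\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Sing}{Sing}
\numberwithin{equation}{section}

\begin{document}
\title[Bubbling in holomorphic families]{Bubbling of Hermitian--Yang--Mills connections in holomorphic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the bubbling of Hermitian--Yang--Mills connections in a holomorphic one-parameter family is governed by the germ of the underlying sheaf, in every dimension and rank and for every type of singularity. To the germ we attach finitely many rational exponents, algebraic bubbles and semistable cones. We prove that bubbles appear only at the corresponding powers of the parameter, up to logarithmic factors, and that the cones give all the limits in between. When the cones have polystable reflexive hulls, the logarithms disappear and the analytic bubbles are the algebraic ones. Over surfaces this computes the whole bubble tree. An example in dimension three shows that the logarithms cannot be removed in general.
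\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A sequence of Hermitian--Yang--Mills (HYM) connections with bounded energy on a K\"ahler manifold of dimension $n\geq2$ subconverges away from a subvariety of codimension at least two \cite{U,Tian,BS}. To see what is lost at a point of this subvariety, one magnifies the connections about the point. This produces a HYM connection on $\CC^n$ together with a blow-up cycle, and there are two possibilities:
\begin{itemize}
\item the limit is invariant under dilations, and we call it a \emph{cone};
\item it is not, and we call it a \emph{bubble}.
\end{itemize}
When the connections live on the fibers of a holomorphic family of bundles, one would like to read off from the family at which scales bubbles appear and what the limits are.

Two neighboring questions are well understood. The limit taken without rescaling is algebraic, by work of Li \cite{Li}, Greb--Sibley--Toma--Wentworth \cite{GSTW} and Zhou \cite{Zhou}. The tangent cone of a single singular HYM connection is determined by the stalk of its sheaf, by work of Chen and Sun \cite{CS1,CS2,CS3}.

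For the bubbles themselves there are algebraic models over surfaces, due to Buchdahl \cite{Bu}, Markushevich--Tikhomirov--Trautmann \cite{MTT} and Chen \cite{C25}. Our starting point is \cite{C25}. There a rank two family over a surface is blown up once, and is called fertile if it has an extension whose restriction to the exceptional plane is trivial along the line at infinity and has nontrivial reflexive hull. A family need not be fertile, but for singularities of the type $\Ocal\oplus\mathcal I$ it becomes so after elementary modifications. The relation with connections remains an analogy in that paper. On threefolds, \cite{C26} gives conditional evidence that analytic and algebraic bubbles can differ. For K\"ahler--Einstein metrics, an algebraic description of bubbling was proposed by Sun \cite{Sun} and de Borbon--Spotti \cite{dBS}, and Odaka \cite{Od} constructed algebraic candidates by weighted blow-ups.

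In this paper we construct algebraic bubbles for an arbitrary family and prove that they control the connections. By a \emph{family} we mean a germ, at the origin of $\CC^n\times\CC$ with coordinates $(x,t)$, of a coherent sheaf $\Ecal$ of rank $r$ which is flat over the $t$-line, is locally free where $t\neq0$, and has torsion free central fiber $\Ecal_0$. The singularities of $\Ecal_0$ need not be isolated.

For a torsion free sheaf $F$, let $\Ccal(F)$ be the codimension two cycle of $F^{**}/F$. Put $S=\CC[x_1,\dots,x_n]$. A \emph{semistable cone} is a torsion free $\QQ$-graded $S$-module $W$ which is slope semistable of degree zero. It has a \emph{multiplicity} $k(W)\geq 0$, which is the length of $W^{**}/W$ if $n=2$ and a normalized discriminant if $n\geq3$ (see Section \ref{S:cones}). Let $\Gr W$ be the sum of its Jordan--H\"older factors. The HYM cone connection on $(\Gr W)^{**}$ and the cycle $\Ccal(\Gr W)$ form a cone in the analytic sense, which we denote by $\TT(W)$.

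\subsection*{Main results}
We first show that a family which is not locally free has exactly one rescaling $x=t^\alpha y$ that is a semistable cone at infinity without being a cone itself (Proposition \ref{P:critical}). Iterating this rescaling gives the following.

\begin{thm}\label{T:alg}
For a family $\Ecal$ which is not locally free, the iteration stops after finitely many steps. It produces rational numbers $0<\alpha_1<\dots<\alpha_m$, semistable cones $W^{(0)},\dots,W^{(m)}$ and torsion free algebraic sheaves $F^{(1)},\dots,F^{(m)}$ on $\CC^n$, depending only on $\Ecal$, such that:
\begin{enumerate}
\item after a ramified base change, $F^{(i)}$ is the central fiber of a family $\Ecal^{(i)}$ which agrees for $t\ne0$ with the pull-back of $\Ecal$ under $x=t^{\alpha_i}y$;
\item $W^{(0)}$ is the tangent cone of $\Ecal_0$ at the origin, $F^{(i)}$ has cone $W^{(i-1)}$ at infinity and tangent cone $W^{(i)}$ at the origin, and $W^{(m)}=S^{\oplus r}$;
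\item $k(W^{(i)})\leq k(W^{(i-1)})$, and in the case of equality $W^{(i-1)}$, $F^{(i)}$ and $W^{(i)}$ have the same reflexive hull.
\end{enumerate}
\end{thm}

Now let $\omega_t$ be K\"ahler metrics near $0\in\CC^n$ with coefficients smooth in $(x,t)$, in coordinates for which $\omega_0$ is Euclidean at $0$. For $t\neq0$ let $H_t$ be a HYM metric on $\Ecal_t$ over a fixed ball, with a fixed Einstein constant and Chern connection $A_t$. We call $(H_t)$ \emph{bounded} if near the origin, uniformly in $t$, the energy of $A_t$ is bounded, each germ of a section of $\Ecal$ has bounded norm, and a generator of $\det\Ecal$ has norm bounded above and away from zero. We call it \emph{convergent} if moreover $H_t(s,s')$ converges in $L^1$ near the origin as $t\to0$, for all germs of sections $s,s'$.

For a family of stable bundles on a compact K\"ahler manifold which degenerates to a stable torsion free sheaf, the HYM metrics are automatically convergent (Proposition \ref{P:compact}). Since $\omega_t$ may vary, the center of the rescalings can be any holomorphic arc.

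Given a sequence $(t,\lambda)\to(0,0)$, a \emph{limit at scale $\lambda$} is a subsequential limit of the pull-backs of $A_t$ under $x=\lambda y$. Put $L=\log(1/|t|)$. Our main result is the following.

\begin{thm}\label{T:main}
Let $\Ecal$ be as in Theorem \ref{T:alg} and let $(H_t)$ be bounded. There is a constant $C$ such that the windows
$$
I_i=\big[\,|t|^{\alpha_i}L^{-C},\ |t|^{\alpha_i}L^{C}\,\big],\qquad 1\leq i\leq m,
$$
have the following properties.
\begin{enumerate}
\item If $\lambda$ lies between $I_{i+1}$ and $I_i$ (above $I_1$ for $i=0$, below $I_m$ for $i=m$), then the limit at scale $\lambda$ is $\TT(W^{(i)})$. Its energy density is $k(W^{(i)})$.
\item If $k(W^{(i)})<k(W^{(i-1)})$, then every sequence $t\to0$ has a bubble at some scale in $I_i$. Otherwise all limits at scales in $I_i$ are cones.
\item Suppose that $W^{(0)},\dots,W^{(i-1)}$ have polystable reflexive hulls. Then in (1) the conditions that $\lambda$ lie above or below $I_i$ can be weakened to $\lambda/|t|^{\alpha_i}\to\infty$ or $\lambda/|t|^{\alpha_i}\to0$. Every limit under $x=t^{\alpha_i}y$ is a HYM connection on $(F^{(i)})^{**}$ with blow-up cycle $\Ccal(F^{(i)})$. If $(H_t)$ is convergent, this limit exists without passing to a subsequence.
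\end{enumerate}
\end{thm}

Over surfaces the polystability hypothesis always holds, and we can also find all the centers.

\begin{thm}\label{T:surf}
Let $n=2$ and suppose that $\Ecal$ is not locally free. Then $\Ecal$ determines a finite rooted tree and, for each vertex $v$, a rational number $\alpha_v>0$, a center $x_v(t)$ which is polynomial in a root of $t$, and a vector bundle $\Bcal_v$ on $\PP^2$ trivial along the line at infinity. For all convergent $(H_t)$ the following hold.
\begin{enumerate}
\item Under $x=x_v(t)+t^{\alpha_v}y$, the connections $A_t$ converge as $t\to0$, away from one point for each child of $v$, to an instanton with holomorphic bundle $\Bcal_v$.
\item The sum of the numbers $c_2(\Bcal_v)$ is the length of $\Ecal_0^{**}/\Ecal_0$. Every non-flat rescaled limit, for any scales and any centers tending to the origin, is one of these instantons up to a translation and a complex dilation.
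\item On a small fixed ball, $|t|^{2\max_v\alpha_v}\sup|F_{A_t}|$ has a finite positive limit.
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{itemize}
\item The logarithms are necessary. Proposition \ref{P:log} gives a family on $\CC^3$ with the single exponent $1/2$ and a bubble at a scale at most $C|t|^{1/2}L^{-1/8}$.
\item If the hypothesis of Theorem \ref{T:main}(3) fails, we do not determine the exact logarithmic factors or the individual bubbles inside a window. We also do not prove boundedness for compact families whose central fiber is strictly semistable.
\item Some condition tying $H_t$ to the central fiber is needed, since families which are isomorphic for $t\neq0$ can have different exponents (Example \ref{E:surf}).
\end{itemize}
\end{rmk}

The main difficulty is that the cones can be singular in codimension two, so there is no smooth model along the necks to compare with. We replace it by an approximate mean value inequality for sections which almost satisfy the relations of a cone (Lemma \ref{L:mean}). Its errors can be summed along a whole neck, and this carries bounds for $H_t$ from one family to the next. The cones are then identified by a three circle argument in the manner of Donaldson--Sun \cite{DS} and Chen--Sun \cite{CS1}. Theorems \ref{T:alg}, \ref{T:main} and \ref{T:surf} are proved in Sections \ref{S:alg}, \ref{S:an} and \ref{S:surf}. The last section contains examples.

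\section{Algebraic bubbles}\label{S:alg}
In this section we construct the critical rescaling of a family and prove Theorem \ref{T:alg}.

\subsection{Cones}\label{S:cones}
All modules are finitely generated and all gradings are by $\QQ$. Let $V_\bullet$ be a finite graded free resolution of a graded $S$-module $W$, and let $w_{ij}$ be the degrees of a basis of $V_i$. Put
$$
\deg W=-\sum_{i,j}(-1)^iw_{ij},\qquad k(W)=-\frac12\sum_{i,j}(-1)^iw_{ij}^2.
$$
These numbers depend only on the Hilbert series, so they are additive. If $W$ is supported in codimension at least one, then $\deg W$ is the degree of its codimension one cycle. If it is supported in codimension at least two, then $-k(W)$ is the degree of its codimension two cycle.

\begin{defi}
A torsion free graded module $W$ is a \emph{semistable cone} if $\deg W=0$ and all graded submodules have degree at most $0$. It is \emph{stable} if the nonzero graded submodules of smaller rank have negative degree, and \emph{polystable} if it is a direct sum of stable cones.
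\end{defi}

For $\gamma\in[0,1)$, let $\underline W_\gamma$ be the sheaf on $\PP^{n-1}$ defined by $\bigoplus_{j\in\ZZ}W_{\gamma+j}$. Then a torsion free $W$ is a semistable cone exactly when each nonzero $\underline W_\gamma$ is slope semistable of slope $\gamma$. So for a semistable cone of rank $r$, all degrees lie in $\frac1{r!}\ZZ$ and
$$
k(W)\in k_0\ZZ,\qquad k_0=\frac1{2(r!)^2}.
$$
If $n\geq3$, then $k(W)=\sum_\gamma(c_1^2/(2\rk)-\ch_2)(\underline W_\gamma)\geq0$ by Bogomolov's inequality. If $n=2$, then $W^{**}=S^{\oplus r}$ and $k(W)=\dim W^{**}/W$.

\begin{lem}\label{L:hom}
If a nonzero homogeneous map $W\to W'$ of semistable cones raises degrees by $c$, then $c\geq0$. In particular, a semistable cone has no elements of negative degree.
\end{lem}
\begin{proof}
The coimage $Q$ has $\deg Q\geq0$, and the image has degree $\deg Q-c\rk Q\leq0$.
\end{proof}

Let $v$ be a monomial valuation with positive rational weights on a ring of convergent power series. A \emph{good valuation} on a module $M$ is a function
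$$
\nu(s)=\sup\Big\{\min_j\big(v(h_j)+w_j\big): s=\sum h_js_j\Big\},
$$
where the $s_j$ generate $M$ and $w_j\in\QQ$. We use the following standard consequences of the Artin--Rees and Nakayama lemmas \cite{LvO}. Good valuations restrict to good valuations on submodules. Every finite graded free resolution of $\gr M$ is the initial complex of a filtered free resolution of $M$. Conversely, a filtered free complex whose initial complex resolves $G$ is a resolution of a module with associated graded $G$.

The next lemma reformulates the main result of \cite{CS2}. A valuative treatment of that result is given by Hada \cite{Ha}.

\begin{lem}\label{L:tangent}
Let $v$ be the order of vanishing on $\CC\{x\}$. A torsion free $\CC\{x\}$-module $N$ has a unique good valuation for which $\gr N$ is a semistable cone. We call $\gr N$ the \emph{tangent cone} of $N$.
\end{lem}
\begin{proof}
By \cite[Theorem 1.4]{CS2}, $N^{**}$ has a reflexive extension $\Ncal$ to the blow-up of the origin whose restriction to the exceptional divisor $E$ has Harder--Narasimhan slopes $\mu_1>\dots>\mu_l>\mu_1-1$. Let $\Ncal_a\subset\Ncal$ be the preimage of the $a$-th step of the Harder--Narasimhan filtration. Assign the value $\mu_a+j$ to $\Ncal_a(-jE)$. The successive quotients of this filtration are semistable, with slope equal to the assigned value. By coherence of direct images and relative Serre vanishing, it pushes down to a good valuation on $N^{**}$ whose graded module is a semistable cone. Restricting to $N$ changes the graded module only in codimension at least two.

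If $\nu$ and $\nu'$ are two such valuations, then $\nu'-\nu$ is bounded below and takes values in a discrete set. Let $c$ be its minimum. The identity induces a nonzero map of graded modules raising degrees by $c$, so $c\geq0$. By symmetry $\nu=\nu'$.
\end{proof}

\subsection{The critical exponent}
Let $M$ be the stalk of a family $\Ecal$, and let $W$ be the tangent cone of $M/tM$. For rational $\alpha>0$ we use the valuation with $v(x_j)=1$ and $v(t)=1/\alpha$, whose graded ring is $S[t]$.

\begin{defi}
The exponent $\alpha$ is \emph{admissible} if $M$ has a good valuation such that $G=\gr M$ has no $t$-torsion and $G/tG$ is a semistable cone.
\end{defi}

In this case $G/tG=\gr(M/tM)$, so $G/tG=W$ by Lemma \ref{L:tangent}. Admissibility plays the role of triviality at infinity in \cite{C25}.

Fix a finite graded free resolution $(V_\bullet,P)$ of $W$. We always assume that its degrees are congruent modulo $\ZZ$ to degrees of $W$, and that the basis of $V_0$ maps to nonzero elements $\sigma_j\in W$, of degrees $w_j\geq0$. Each entry of $P$ has a prescribed degree $e$, the difference of the degrees of two basis vectors. A \emph{lift} of $P$ is a free resolution $D(x,t)$ of $M$ such that each entry of $D(x,0)$ is the corresponding entry of $P$ plus terms of order greater than $e$. Lifts exist: lift $P$ first to a resolution of $M/tM$ and then, by flatness, to one of $M$. Set
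$$
\alpha(D)=\min\Big\{\frac{b}{e-|a|}:\ x^at^b\text{ occurs in an entry of degree }e>|a|\Big\}\in(0,\infty].
$$
The finite values of $\alpha(D)$ lie in a discrete subgroup of $\QQ$ which depends only on $V_\bullet$.

\begin{lem}\label{L:lift}
An exponent $\alpha$ is admissible if and only if $\alpha\leq\alpha(D)$ for some lift $D$. The valuation on $M$ is then unique, and $G\cong W[t]$ if and only if $\alpha<\alpha(D)$ for some lift $D$.
\end{lem}
\begin{proof}
If $\alpha\leq\alpha(D)$, then $D$ is filtered and its initial complex $D^{\rm in}$ is congruent to $P$ modulo $t$. By the graded Nakayama lemma, $D^{\rm in}$ resolves a module $G$ without $t$-torsion, and $G/tG=W$. Conversely, if $\alpha$ is admissible, lift $P$ to a graded resolution of $G$ and then to a filtered resolution $D$ of $M$. This is a lift with $\alpha\leq\alpha(D)$.

Given two valuations, we obtain as in Lemma \ref{L:tangent} a nonzero map $G\to G'$ raising degrees by $c=\min(\nu'-\nu)$. Divide it by the largest possible power $t^j$ and reduce modulo $t$. Lemma \ref{L:hom} gives $c\geq j/\alpha\geq0$, and uniqueness follows.

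Finally, $D^{\rm in}=P$ exactly when $\alpha<\alpha(D)$. If $G\cong W[t]$, then $P$ itself resolves $G$, so such a $D$ exists.
\end{proof}

Let $\alpha\leq\alpha(D)$ and let $s_j\in M$ be the generators given by $D$. For a set $I$ of indices write $s_I$ and $\sigma_I$ for the wedge products, and $w_I=\sum_{j\in I}w_j$. Let $\ee$ generate $\det M$, and let $\ee_0$ be a generator of $\det W$ of degree zero. For $|I|=r$ write
$$
s_I=f_I\,\ee,\qquad \sigma_I=g_I\,\ee_0.
$$
Thus $g_I$ is a homogeneous polynomial of degree $w_I$. The ideal $(f_I)$ depends only on $M$, and it contains a power of $t$.

\begin{lem}\label{L:plucker}
We have $v(f_I)\geq w_I$. After scaling $\ee_0$, the part of $f_I(x,0)$ of degree $w_I$ is $g_I$ for all $I$.
\end{lem}
\begin{proof}
Let $c=\min_I(v(f_I)-w_I)$. The parts of weight $w_I+c$ of the $f_I$ define a nonzero map $\bigwedge^rG\to S[t]$ raising degrees by $c$. Divide it by the largest possible power $t^j$ and reduce modulo $t$. The result is $(g_I)$ multiplied by a nonzero polynomial of degree $c-j/\alpha$. So it suffices to show that $c\leq0$.

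Choose $I$ with $g_I\neq0$. The quotient of $M/tM$ by the $s_j$, $j\in I$, has divisor $f_I(x,0)=0$. Since these $\sigma_j$ are independent over $S$, its graded module is $W/\langle\sigma_j:j\in I\rangle$, which has divisor $g_I=0$. The two modules have the same multiplicity, so $f_I(x,0)$ has order $w_I$. Hence $c\leq0$.
\end{proof}

\begin{prop}\label{P:critical}
If $M$ is not free, there is a largest admissible exponent $\alpha(\Ecal)\in\QQ_{>0}$. All smaller exponents are admissible, with $G\cong W[t]$. For $\alpha=\alpha(\Ecal)$ we have $G\not\cong W[t]$.
\end{prop}
\begin{proof}
By Lemma \ref{L:lift} and discreteness, we only need to bound the admissible exponents. Take $P$ minimal and let $t^\ell\in(f_I)$. Lemma \ref{L:plucker} gives $\ell/\alpha\geq\min w_I$, so it suffices to prove
\begin{equation}\label{e:wI}
w_I>0\quad\text{whenever }|I|=r.
\end{equation}
A free submodule of $W$ generated in degree zero is saturated. Indeed, its saturation has degree at most zero, so the two agree in codimension one, and a free module is reflexive. It follows that elements of degree zero which are independent over $\CC$ are independent over $S$, and that $r$ such elements generate $W$. So if $w_I=0$, then $M$ is generated by $r$ elements and is free.
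\end{proof}

Take $\alpha=\alpha(\Ecal)$. The \emph{algebraic bubble} of $\Ecal$ is the $S$-module
$$
F=G/(t-1)G,
$$
filtered by the images $F_{\leq d}$ of $G_{\leq d}$. Explicitly,
\begin{equation}\label{e:Fd}
F_{\leq d}=\bigoplus_{d-1/\alpha<d'\leq d}G_{d'}.
\end{equation}
Its graded module, which we call the cone at infinity, is $W$. In particular $F$ is torsion free.

Write $\alpha=p/q$, with $p$ minimal such that $pw\in\ZZ$ for all degrees $w$ of $W$. Substitute $x=\tau^py$ and $t=\tau^q$ in $D$, and divide each entry of degree $e$ by $\tau^{pe}$. The resulting complex is holomorphic near $\CC^n\times\{0\}$. At $\tau=0$ it is the resolution $D^{\rm in}(y,1)$ of $F$. Hence it resolves a flat family $\Ecal'$ with central fiber $F$, equal to the pull-back of $\Ecal$ for $\tau\neq0$. We call $\Ecal'$ the \emph{rescaled family}. It is generated by the sections $\tau^{-p\nu(s)}s$ with $s\in M$, so it does not depend on any choices. The generators $s'_j=\tau^{-pw_j}s_j$ satisfy
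\begin{equation}\label{e:fprime}
s'_I=f'_I\,\ee,\qquad f'_I=\tau^{-pw_I}f_I(\tau^py,\tau^q).
\end{equation}
By Lemma \ref{L:plucker}, the $f'_I$ are holomorphic and not all divisible by $\tau$. Therefore $\ee$ also generates $\det\Ecal'$.

\subsection{Proof of Theorem \ref{T:alg}}
We compare the two cones of $F$ by means of the following form of Bogomolov's inequality.

\begin{lem}\label{L:ruled}
Let $X$ be a ruled surface with a section $\Gamma$ such that $\Gamma^2>0$. Let $\Vcal$ be a torsion free sheaf with $c_1=0$ whose restriction to $\Gamma$ is a semistable bundle. Then $c_2(\Vcal)\geq0$. If equality holds, $\Vcal$ is locally free and trivial on every fiber.
\end{lem}
\begin{proof}
The class $\Gamma$ is nef, and all subsheaves of $\Vcal$ have $c_1\cdot\Gamma\leq0$. Take a filtration of maximal length with torsion free quotients $\Vcal_a$ such that $c_1(\Vcal_a)\cdot\Gamma=0$. The nonzero subsheaves of $\Vcal_a$ of smaller rank have $c_1\cdot\Gamma\leq-1$, and their degrees for a fixed ample class $A$ are bounded above. So $\Vcal_a$ is stable for the ample class $\Gamma+\epsilon A$ when $\epsilon$ is small. Bogomolov's inequality and the Hodge index theorem give
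$$
\ch_2(\Vcal_a)\leq c_1(\Vcal_a)^2/(2\rk\Vcal_a)\leq0.
$$
Summing gives $c_2(\Vcal)\geq0$. In the case of equality, each $\Vcal_a$ is locally free with numerically trivial Chern classes, hence flat \cite{D85} and trivial on the fibers. An extension of trivial bundles on $\PP^1$ is trivial.
\end{proof}

\begin{prop}\label{P:drop}
Let $F$ and $W$ be as above, and let $W'$ be the tangent cone of $F$ at a point $y_0\in\CC^n$.
\begin{enumerate}
\item We have $k(W')\leq k(W)$.
\item If $k(W')=k(W)$, then $W'$ and the translate of $F$ by $-y_0$ have reflexive hull $W^{**}$, and $\dim W_{\leq d}\leq\dim W'_{\leq d}$ for all $d$.
\item If in addition these dimensions agree for all $d$, then $F$ is the translate of $W$ by $y_0$, and $y_0\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
A translation does not change the cone at infinity, so we move $y_0$ to the origin. We claim that for any filtered module $F$ with semistable cone $W$ at infinity, (1) holds, and that in the case of equality there is a filtered map $F\to W^{**}$ inducing the inclusion $W\subset W^{**}$.

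We may assume $n\geq3$. Indeed, if $n=2$, apply the claim to $F[x_3]$ and then set $x_3=0$. We may also assume that all degrees are integers. For this, pull back by $x_j=z_j^{r!}$ and multiply degrees by $r!$. Both cones are replaced by their pull-backs, which are semistable \cite[Lemma 3.2.2]{HL}, and both multiplicities are multiplied by $(r!)^2$. A map as in the claim descends because $S$ is a graded direct summand of $\CC[z]$.

Let $Y$ be the blow-up of $\PP^n$ at the origin. It has a ruling $\pi:Y\to\PP^{n-1}$ with two sections, the exceptional divisor $E_0$ and the hyperplane at infinity $E_\infty$. The Rees modules of the valuation at the origin and of the filtration at infinity extend $F$ to a torsion free sheaf $\bar F$ on $Y$, with restrictions $\underline W'$ to $E_0$ and $\underline W$ to $E_\infty$. Both have degree zero, so $c_1(\bar F)=0$. If $h$ is the pull-back of the hyperplane class under $\pi$, then $E_\infty-E_0=h$ and
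$$
k(W)-k(W')=c_2(\bar F)\,(E_\infty-E_0)\,h^{n-3}=c_2(\bar F)\,h^{n-2}.
$$
Let $\Gamma\subset\PP^{n-1}$ be a general complete intersection curve of high degree. Then $\bar F$ is torsion free on $\pi^{-1}(\Gamma)$, and $\underline W|_\Gamma$ is a semistable bundle by the Mehta--Ramanathan theorem \cite[Theorem 7.2.1]{HL}. Lemma \ref{L:ruled} gives (1).

Suppose that equality holds. The fibers along which $\bar F$ is locally free and trivial form a Zariski open set $U\subset\PP^{n-1}$. It contains $\Gamma$, so its complement has codimension at least two. Over $U$ we have $\bar F=\pi^*\underline W$. An element of $F$ therefore defines an element of $\bigoplus_dH^0(U,\underline W(d))=W^{**}$ with the same leading term along $E_\infty$. This proves the claim.

Thus $F\subset W^{**}$ with the induced filtration, and the quotient has graded module $W^{**}/W$, of codimension at least two. By the uniqueness in Lemma \ref{L:tangent}, $W'\subset W^{**}$ is the module of lowest forms of elements of $F$. Now $\dim W_{\leq d}$ is the dimension of $F\cap W^{**}_{\leq d}$, while $\dim W'_{\leq d}$ is the dimension of the projection of $F$ to $W^{**}_{\leq d}$. This gives (2).

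If the dimensions always agree, then $F$ is closed under these projections, so $F=W$ as filtered modules. Suppose that no translation was made. Then the maps $W_d\to F_{\leq d}\to G_d$ given by \eqref{e:Fd} form an $S$-linear section of $G\to W$. Hence $G\cong W[t]$, contrary to Proposition \ref{P:critical}.
\end{proof}

\begin{cor}\label{C:chain}
Consider an infinite sequence of families, none locally free, in which each is the germ of the rescaled family of its predecessor at some point $y_0$. Then all but finitely many steps are as in Proposition \ref{P:drop}(3).
\end{cor}
\begin{proof}
The multiplicities are non-increasing in $k_0\ZZ_{\geq0}$, so they become constant. From then on the cones are graded submodules of one module, and the functions $d\mapsto\dim W_{\leq d}$ form a non-decreasing sequence. Take preimages in a graded free module and pass to initial submodules for a monomial order. By Maclagan's theorem \cite{Mac} and the ascending chain condition, every infinite sequence of monomial submodules has a term which contains a later one. So the functions increase strictly only finitely often.
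\end{proof}

Now put $\Ecal^{(0)}=\Ecal$. As long as $\Ecal^{(i-1)}$ is not locally free at the origin, let $\Ecal^{(i)}$ be the rescaled family of its germ there. Composing the substitutions defines $\alpha_i$. Since $y_0=0$ at every step, Corollary \ref{C:chain} shows that the process stops. The remaining assertions of Theorem \ref{T:alg} follow from the construction and Proposition \ref{P:drop}. \qed

\section{Formation of singularities of HYM connections}\label{S:an}
In this section we prove Theorem \ref{T:main}. Multiplying $H_t$ by the exponential of a multiple of a K\"ahler potential does not affect rescaled limits. So in local arguments we assume $\Lambda_{\omega_t}F_{A_t}=0$. We suppress the indices of sequences and pass to subsequences freely. Constants $C,c>0$ are independent of $t$ and of the scale.

\subsection{Limits}
We use the following known facts. See \cite[Section 2.1]{CS3} for an account in the local setting.

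\emph{Compactness} \cite{U,BS}, \cite[Theorem 4.3.3]{Tian}. Consider HYM connections $A$ with locally bounded energy, for smoothly convergent K\"ahler metrics. Up to unitary gauge, a subsequence converges to an admissible (that is, locally finite energy) HYM connection $A_\infty$ on a reflexive sheaf $E_\infty$. There is an effective codimension two cycle $\Ccal$ with
\begin{equation}\label{e:current}
\ch_2(A)\longrightarrow\ch_2(A_\infty)-[\Ccal]
\end{equation}
as currents, and the convergence is smooth outside $|\Ccal|\cup\Sing E_\infty$. The energy measure is $-8\pi^2\ch_2(A)\wedge\omega^{n-2}/(n-2)!$.

\emph{Sections} \cite{BS}. For a holomorphic section $s$ and an admissible HYM metric, $|s|$ is locally bounded and $\log|s|$ is subharmonic. Hence, along a convergent sequence, sections bounded in $L^2$ are locally uniformly bounded, and they subconverge to sections of $E_\infty$.

\emph{Monotonicity} \cite{Pr}, \cite[Section 2.1]{Tian}. Let $\Theta_t(\lambda)$ be the energy of $A_t$ on the geodesic ball of radius $\lambda$ about the origin, divided by $8\pi^2$ times the volume of the ball of radius $\lambda$ in $\CC^{n-2}$, and multiplied by $e^{C\lambda^2}$. For a suitable $C$ it is non-decreasing, hence uniformly bounded. A limit is a cone exactly when its density ratio is constant.

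\emph{Cones} \cite[Theorem 2.23]{CS1}, \cite[Lemma 2.6]{CS3}. Let $R=\sum x_j\partial/\partial x_j$. A \emph{cone metric} on a reflexive graded module is an admissible HYM metric such that $\nabla_R\sigma=w\sigma$ for all $\sigma$ of degree $w$. A reflexive polystable cone $Q$ has one, obtained by pulling back the Bando--Siu metrics of the $\underline Q_\gamma$ and multiplying by $|x|^{2\gamma}$. Conversely, a limit which is a cone has curvature annihilated by the radial field, and so its connection is of this form. Expanding a holomorphic section of $\bigwedge^\bullet Q$ into homogeneous terms gives
\begin{equation}\label{e:expand}
\|s\|_\lambda^2:=\fint_{B_\lambda}|s|^2=\sum_{w\in\frac1{r!}\ZZ}c_w\lambda^{2w},\qquad c_w\geq0.
\end{equation}

\begin{lem}\label{L:density}
The density of $\TT(W)$ is $k(W)$. The density ratio of any limit tends to elements of $k_0\ZZ$ at zero and at infinity. In particular, if it varies by less than $k_0$, the limit is a cone.
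\end{lem}
\begin{proof}
Consider a cone with module $Q$ and cycle $\Ccal$. If $n=2$, its connection is flat. If $n\geq3$, the form $-\ch_2(A_\infty)$ is pulled back from an integrable form on $\PP^{n-1}$, and it contributes the degree of that form to the density. By Crofton's formula, this degree is an average of integrals over planes. Almost every plane misses the singular sets of the reflexive sheaves $\underline Q_\gamma$, so by Chern--Weil theory the degree is $k(Q)$. Thus the density is $k(Q)+\deg\Ccal\in k_0\ZZ$. For $\TT(W)$ this is $k(\Gr W)=k(W)$. By a diagonal argument, the densities at zero and at infinity of an arbitrary limit are the densities of other limits with constant ratio.
\end{proof}

The next lemma identifies blow-up cycles. The use of transverse slices follows Sibley--Wentworth \cite{SW}. Consider a convergent sequence of HYM bundles $E$ with limit $(E_\infty,\Ccal)$. Suppose that $E$ is resolved by a holomorphic complex $D$ on fixed trivial bundles $V_\bullet$, with augmentation $s:V_0\to E$. Suppose that $D$ converges locally uniformly to a resolution $D_\infty$ of a torsion free sheaf $F$. On the locally free locus of $F$, choose a smooth right inverse $\iota$ of $V_0\to F$ and put $\Phi=s\iota$. On each compact subset of this locus, $\Phi:F\to E$ is eventually an isomorphism.

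\begin{lem}\label{L:cycle}
\begin{enumerate}
\item Let $\Psi:F^{**}\to E_\infty$ be an isomorphism. Suppose that on each compact set outside some subvariety of codimension at least two, $\Phi$ is eventually homotopic to $\Psi$ through isomorphisms. Then $\Ccal=\Ccal(F)$.
\item Suppose that $|s|$ is locally bounded, and that $|\bigwedge^rs|$ is locally bounded below on the locally free locus of $F$. Then $\Phi$ subconverges to an isomorphism $\Psi:F^{**}\to E_\infty$, and (1) applies.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Enlarge the subvariety so that it contains $|\Ccal|$ and $\Sing F$. Near a general point of a codimension two component, foliate by small transverse balls $\BB\subset\CC^2$. A complex of bundles on $\BB$, with differentials defined and exact on $\partial\BB$, has a class in $K(\BB,\partial\BB)$. This group is identified with $\ZZ$ by $\ch_2$. For a general slice, the complex $(V_\bullet,D_\infty)\to F^{**}\cong E_\infty$ resolves $(F^{**}/F)|_\BB$. So its class is the length of this sheaf \cite{AH}, which is the multiplicity of the component in $\Ccal(F)$.

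On $\partial\BB$ this complex is the uniform limit of the exact complexes $(V_\bullet,D)\to E_\infty$ with last map $\Psi\Phi^{-1}s$, so these eventually have the same class. Since $D$ resolves $E$ on all of $\BB$, it is the class of $\Psi\Phi^{-1}:E\to E_\infty$. By hypothesis this map is homotopic to the gauge identification. So the class equals $\int_\BB(\ch_2(A_\infty)-\ch_2(A))+o(1)$, uniformly in the slice. Integrating over the slices and using \eqref{e:current} proves (1).

(2) The maps $s$ subconverge to a holomorphic map which kills the image of $D_\infty$. It defines $\Psi:F\to E_\infty$, which is an isomorphism in codimension one by the lower bound.
\end{proof}

In particular, if $(H_t)$ is bounded, then every unrescaled limit is $\Ecal_0^{**}$ with cycle $\Ccal(\Ecal_0)$. The metrics are convergent exactly when the limiting metric on $\Ecal_0^{**}$ is unique.

\begin{prop}\label{P:compact}
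Let $X$ be a compact K\"ahler manifold, and let $\Ecal$ be a flat family of stable torsion free sheaves on $X$ over a disc, locally free for $t\neq0$. Normalize the HYM metrics $H_t$ of \cite{D85,UY} so that $\det H_t$ extends to a continuous metric on $\det\Ecal$. Then $(H_t)$ is convergent near every point of $X$.
\end{prop}
\begin{proof}
The energy is topological. Cover $X$ by finitely many balls, with generators of $\Ecal$ defined near their closures. Let $N_t$ be the largest supremum of the norm of a generator on its ball. Every germ of a section along $X\times\{0\}$ is then $O(N_t)$. Dividing sections by $N_t$ and taking a limit gives a map $\Ecal_0\to E_\infty$. It is nonzero by the mean value inequality and bounded convergence. Since $E_\infty$ is polystable of the same slope \cite{BS} and $\Ecal_0$ is stable, the map has nonzero determinant. Hence $N_t$ is bounded. By Lemma \ref{L:cycle}(2), each limit is an admissible HYM metric on the stable sheaf $\Ecal_0^{**}$ with prescribed determinant, and such a metric is unique.
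\end{proof}

\subsection{Growth of sections along a neck}
Let $W$ be a semistable cone with a presentation $V_1\xrightarrow{P_1}V_0\xrightarrow{\sigma}W$, and suppose that $W^{**}$ has a cone metric $H_C$. Let $Z$ be the union of the origin and $\Sing W$, and let $\dd$ be the distance to $Z$. Outside $Z$, give $V_0$ the metric for which the basis is orthogonal with lengths $|x|^{w_j}$. Change it on the orthogonal complement of $\im P_1$ so that $\sigma$ maps this complement isometrically onto $(W,H_C)$, and call the result $K$.

We view a tuple $s=(s_j)$ of sections of a Hermitian bundle $E$ as a map $V_0\to E$. We write $|s|$ and $|s|_K$ for its Hilbert--Schmidt norms with respect to the standard metric and to $K$. The rescaled tuple
$$
s^\lambda_j(y)=\lambda^{-w_j}s_j(\lambda y)
$$
satisfies $|s^\lambda|_K(y)=|s|_K(\lambda y)$.

The $\sigma_j$ are locally bounded for $H_C$, and $|\ee_0|$ is constant. So on the unit sphere $H_C$ is bounded by a multiple of the quotient metric, and the ratio of the determinants is comparable to $\sum|g_I|^2$. The \L ojasiewicz inequality and homogeneity give an $\ell>1$ with
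\begin{equation}\label{e:K}
C^{-1}|s|\leq|s|_K\leq C\dd^{-\ell}|s|\qquad\text{on }B_2.
\end{equation}
Put $\kappa=1/\ell$. Since $Z$ has real codimension at least four,
\begin{equation}\label{e:tube}
\int_{B_2\cap\{\dd\leq\eta\}}\dd^{-1}\leq C\eta^3.
\end{equation}

\begin{lem}\label{L:mean}
There are $b,C>0$ with the following property. Let $E$ be a HYM bundle near $\overline B_1$ for a K\"ahler metric $\omega$, and let $s:V_0\to E$ be holomorphic. Suppose that on $B_1$
$$
|s|\leq N,\qquad |sP_1|\leq\epsilon N,\qquad|\omega-\omega_\euc|\leq\epsilon.
$$
Then
$$
\fint_{B_{1/2}}|s|_K^\kappa\leq\fint_{B_1}|s|_K^\kappa+C\min(1,\epsilon)^bN^\kappa.
$$
\end{lem}
\begin{proof}
Let $N=1$ and $u=|s|_K^\kappa$, so that $u\leq C\dd^{-1}$. By \eqref{e:tube} we may assume that $\epsilon$ is small. Let $\psi\geq0$ be the radial $C^{1,1}$ function supported in $\overline B_1$ with Euclidean Laplacian
$$
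\Delta\psi=|B_1|^{-1}\mathbf 1_{B_1}-|B_{1/2}|^{-1}\mathbf 1_{B_{1/2}}.
$$
We need a lower bound for $\int u\Delta\psi$. For small $\eta$, choose a cutoff $\chi$ which is $0$ on $\{\dd\leq\eta\}$ and $1$ on $\{\dd\geq3\eta\}$, with $|\nabla^j\chi|\leq C\eta^{-j}$. By \eqref{e:tube},
\begin{equation}\label{e:near}
\int u\,\big|\Delta((1-\chi)\psi)\big|\leq C\eta.
\end{equation}
Pull back a partition of unity from projective space by $g=(g_I)$. This gives $\chi\psi=\sum_I\psi_I$, where $\psi_I\geq0$ is supported in $\{\dd\geq\eta,\ |g_I|\geq c|g|\}$ and $\|\psi_I\|_{C^{1,1}}\leq\eta^{-C}$.

Where $g_I\neq0$, define a holomorphic map $\Phi_I:W\to E$ by $\Phi_I\sigma_j=s_j$ for $j\in I$. Then $|\Phi_I|=|\Phi_I\sigma|_K$ and $s-\Phi_I\sigma=s\Pi_I$, where $\Pi_I$ is the projection onto $\im P_1$ along the basis vectors indexed by $I$. On the support of $\psi_I$, the projection $\Pi_I$ is bounded by Cramer's rule, and the nonzero singular values of $P_1$ are at least $\eta^C$ by the \L ojasiewicz inequality. Hence $|s-\Phi_I\sigma|_K\leq\epsilon\eta^{-C}$. So $u_I=|\Phi_I|^\kappa$ satisfies, on this support,
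\begin{equation}\label{e:uI}
|u-u_I|\leq\epsilon^\kappa\eta^{-C},\qquad u_I\leq\eta^{-C}.
\end{equation}
The curvature $F_C$ of $H_C$ is locally integrable, and $|\Lambda_\omega F_C|\leq C\epsilon|F_C|$. Since $\Phi_I$ is holomorphic, the Bochner formula gives $\Delta_\omega u_I\geq-C\epsilon|F_C|u_I$ as distributions. Therefore
$$
\int u_I\,\Delta_\omega\psi_I\ \omega^n\geq-\epsilon\eta^{-C}.
$$
The coefficients of $\Delta_\omega$ involve no derivatives of $\omega$. So we can replace $\omega$ by $\omega_\euc$, and then $u_I$ by $u$ using \eqref{e:uI}, with a total error of at most $\epsilon^\kappa\eta^{-C}$. Together with \eqref{e:near} this gives
$$
\int u\Delta\psi\geq-C\eta-\epsilon^\kappa\eta^{-C}.
$$
Choose $\eta=\epsilon^{\kappa/(C+1)}$.
\end{proof}

We return to a family $\Ecal$ with tangent cone $W$ and HYM metrics $H_t$. Choose a Jordan--H\"older filtration $0=W^0\subset\dots\subset W^l=W$ with stable quotients $Q_a$. By the horseshoe lemma, we can take $P$ block triangular, with a resolution $P^{\Gr}$ of $\Gr W=\bigoplus Q_a$ as its diagonal. Fix an admissible $\alpha$ and a lift $D$ with $\alpha\leq\alpha(D)$. Let $s=(s_j)$ be its generators, and put
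$$
\MM_t(\lambda)=\sup_{B_1}|s^\lambda|.
$$
Fix a small dyadic $\lambda_0$ such that everything is defined on $B_{4\lambda_0}$. Let $D^\lambda$ have entries $\lambda^{-e}D(\lambda y,t)$, let $f_I^\lambda=\lambda^{-w_I}f_I(\lambda y,t)$, and let $\omega^\lambda$ be the rescaled K\"ahler metric. Then $s^\lambda D_1^\lambda=0$. There is a $\delta>0$ such that, for $|t|^\alpha\leq\lambda\leq\lambda_0$,
\begin{equation}\label{e:eps}
|D^\lambda-P|+|f^\lambda-g|+|\omega^\lambda-\omega_\euc|\leq C\epsilon(\lambda),\qquad\epsilon(\lambda)=\lambda^\delta+(|t|^\alpha/\lambda)^\delta.
\end{equation}
This holds on $B_2$, and on any fixed ball once $\lambda$ is small. Indeed, a monomial $x^at^{a'}$ in an entry of degree $e$ acquires the factor $\lambda^{|a|-e}|t|^{a'}$. If $|a|<e$, this is at most $(|t|^\alpha/\lambda)^{e-|a|}$. For the other monomials outside $P$ it is at most a positive power of $\lambda$. The same applies to $f_I$ by Lemma \ref{L:plucker}.

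\begin{prop}\label{P:growth}
For $|t|^\alpha\leq\lambda\leq\lambda_0$ we have
$$
\MM_t(\lambda)\leq C(\log1/\lambda)^C\,\MM_t(2\lambda_0).
$$
If $W^{**}$ is polystable, then $\MM_t(\lambda)\leq C\,\MM_t(2\lambda_0)$.
\end{prop}
\begin{proof}
It suffices to consider dyadic scales. Suppose first that $W^{**}$ is polystable. Choose a cone metric and put $\NN_t(\lambda)=\fint_{B_\lambda}|s|_K^\kappa$. By \eqref{e:K}, \eqref{e:tube} and the subharmonicity of $|s^\lambda|^\kappa$,
$$
C^{-1}\NN_t(\lambda)\leq\MM_t(\lambda)^\kappa\leq C\,\NN_t(2\lambda).
$$
So Lemma \ref{L:mean} and \eqref{e:eps} give
\begin{equation}\label{e:recursion}
\NN_t(\lambda/2)\leq\NN_t(\lambda)+C\epsilon(\lambda)^b\,\NN_t(2\lambda).
\end{equation}
The running maximum of $\NN_t$ therefore grows by a factor of at most $1+C\epsilon^b$ at each step. The sum of $\epsilon^b$ over the dyadic scales is bounded independently of $t$, which proves the second assertion.

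In general, fix $\lambda$ and let $0<\theta<1$. Multiply the basis vectors in the $a$-th block of $V_\bullet$ by $\theta^a$. In the new basis, at each scale $\lambda'\in[\lambda,\lambda_0]$,
\begin{equation}\label{e:conj}
|D^{\lambda'}-P^{\Gr}|\leq C\big(\theta+\theta^{-r}\epsilon(\lambda')\big).
\end{equation}
Repeat the argument with $\Gr W$ in place of $W$, and with $\theta=(\log1/\lambda)^{-1/b}$. There are $O(\log1/\lambda)$ steps, so the terms $\theta^b$ have bounded sum. The quantity $\theta^{-r}\epsilon(\lambda')$ exceeds $1$ at $O(1+\log1/\theta)$ steps, and decays geometrically away from them. Hence the sum of the errors in Lemma \ref{L:mean} is $O(1+\log1/\theta)$, and the total growth is at most $C\theta^{-C}$. Returning to the old basis costs another power of $\theta$.
\end{proof}

\subsection{Proof of Parts (1) and (2) of Theorem \ref{T:main}}
We keep this notation, and assume that $\Theta_t$ and $\big|\log|\ee|_{H_t}\big|$ are bounded.

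\begin{prop}\label{P:neck}
There is a $T>0$ with the following property. Let $(t,\lambda,\Lambda)$ be a sequence with $\Lambda\to\infty$ such that
$$
J=[\lambda\Lambda^{-T},\lambda\Lambda^T]\subset[\,|t|^\alpha,\lambda_0]\qquad\text{and}\qquad\MM_t\leq\Lambda\ \text{ on }J.
$$
Then the limit at scale $\lambda$ is $\TT(W)$. Moreover, if $|I|\leq r$ and $\sigma_I$ is generically nonzero, then $s_I/\|s_I\|_\lambda$ subconverges to a nonzero homogeneous section of degree $w_I$.
\end{prop}
\begin{proof}
In the first three steps we take $T=T_0$ large and assume that $\Theta_t$ varies by at most $k_0/2$ on $J$. Let $J'=[\lambda\Lambda^{-T_0/2},\lambda\Lambda^{T_0/2}]$. By Lemma \ref{L:density}, all limits at scales in $J'$ are cones. For $T_0$ large we also have $\epsilon\leq\Lambda^{-2r-1}$ on $J'$.

\emph{Step 1: homogeneity.} Complete $I$ to a set $I'$ with $g_{I'}\neq0$. Since $s_{I'}=f_{I'}\ee$, \eqref{e:eps} gives
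\begin{equation}\label{e:twosided}
c\Lambda^{-r}\leq\rho^{-w_I}\|s_I\|_\rho\leq\Lambda^r\qquad(\rho\in J').
\end{equation}
Put $\phi(\rho)=\log_2(\|s_I\|_\rho/\|s_I\|_{\rho/2})$ and fix $\mu\notin\frac1{r!}\ZZ$. Eventually there is no $\rho\in J'$ with
\begin{equation}\label{e:three}
\phi(\rho)\leq\mu\leq\phi(\rho/2).
\end{equation}
Otherwise we would obtain, on a cone, a section with $\|s\|_1\leq2^\mu$, $\|s\|_{1/2}=1$ and $\|s\|_{1/4}\leq2^{-\mu}$. By \eqref{e:expand} and the Cauchy--Schwarz inequality it would be homogeneous of degree $\mu$, which is impossible.

Take $\mu_\pm=w_I\pm1/(2r!)$ and fix $j\in\ZZ$. If $\phi(2^j\lambda)\leq\mu_-$, then the same holds at all smaller scales $2^{j'}\lambda$ in $J'$, because \eqref{e:three} fails. If $\phi(2^j\lambda)\geq\mu_+$, the same holds at all larger ones. In either case $\rho^{-w_I}\|s_I\|_\rho$ changes by a factor of at least $c\Lambda^{T_0/(4r!)}$. This contradicts \eqref{e:twosided} if $T_0>8r\cdot r!$. So $s_I/\|s_I\|_\lambda$ subconverges on all of $\CC^n$ to a nonzero section with $\mu_-\leq\phi\leq\mu_+$ at all dyadic scales. By \eqref{e:expand}, it is homogeneous of degree $w_I$.

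\emph{Step 2: the connection.} Let $E$ be the bundle rescaled by $\lambda$, with limit $E_\infty$. We work on compact sets on which the convergence is smooth and $\Gr W$ is locally free. Choose smooth right inverses for the presentations of the $Q_a$. Their sum identifies $\Gr W$ with $W$ as smooth bundles, and gives a right inverse $\iota$ of $\sigma$. Put $\Phi=s^\lambda\iota$. By \eqref{e:eps}, $|\Phi\sigma_j-s_j^\lambda|\leq C\epsilon\Lambda$, so
\begin{equation}\label{e:wedge}
|({\textstyle\bigwedge}\Phi)\sigma_I-s_I^\lambda|\leq C\epsilon\Lambda^r=o(\Lambda^{-r}).
\end{equation}

Let $r_a=\rk W^a$, and let $Q$ be one of the modules
$$
{\textstyle\bigwedge^{r_a}}W^a,\qquad\big({\textstyle\bigwedge^{r_{a-1}}}W^{a-1}\big)\wedge W^a,
$$
taken modulo torsion. Its reflexive hull is $S$ or $Q_a^{**}$, so it has a cone metric. It is generated by some of the $\sigma_I$. Divide $\bigwedge\Phi|_Q$ by the largest of the corresponding norms $\|s_I^\lambda\|_1$. By Step 1, \eqref{e:twosided} and \eqref{e:wedge}, the result subconverges to a nonzero holomorphic map $\Psi:Q\to\bigwedge^\bullet E_\infty$ with $\nabla_R\Psi=0$. The subharmonic function $|\Psi|^2$ is then invariant under dilations. Its spherical means are constant, so $2|\nabla\Psi|^2=\Delta|\Psi|^2=0$.

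For the first choice of $Q$, this shows that $\Phi(W^a)$ converges to a parallel subbundle $E^a\subset E_\infty$. For the second, it shows that the maps induced by $\Phi$ on $Q_a$, after multiplication by constants, converge to a nonzero parallel map $\Psi_a:Q_a\to E^a/E^{a-1}$. Since $Q_a$ is stable, its connection is irreducible, and $\Psi_a$ is an isomorphism. Hence $E_\infty$ is $(\Gr W)^{**}$ with its cone connection.

\emph{Step 3: the cycle.} Change the basis as in \eqref{e:conj}, with $\theta=1/\Lambda$. Then $D^\lambda\to P^{\Gr}$, and the map of Lemma \ref{L:cycle} is $\Phi$ composed with constant scalings of the $Q_a$. By Step 2, after composing with an automorphism close to the identity, it is block triangular, with diagonal blocks close to the $\Psi_a$ up to constant factors. So it is homotopic to $\bigoplus\Psi_a$. By Lemma \ref{L:cycle}(1), the cycle is $\Ccal(\Gr W)$.

\emph{Step 4: the general case.} Choose an integer $N>2\sup\Theta_t/k_0$ and put $T=4NT_0$. On the logarithmic scale, each of the two outer quarters of $J$ consists of $N$ intervals of the form $[\rho\Lambda^{-T_0},\rho\Lambda^{T_0}]$. In each quarter, $\Theta_t$ varies by at most $k_0/2$ on one of them. At the centers of these two intervals, $\Theta_t$ tends to $k(W)$ by Steps 1--3 and Lemma \ref{L:density}. By monotonicity, the variation of $\Theta_t$ on the middle half of $J$ tends to zero. So Steps 1--3 apply to $\lambda$.
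\end{proof}

Now let $(H_t)$ be bounded, and pull back the metrics to each $\Ecal^{(i)}$. The rescaled K\"ahler metrics again have smooth coefficients, and the same $\ee$ generates all the determinants. The generators $s'_j$ of a rescaled family are the $s_j^\lambda$ with $\lambda=|t|^\alpha$, up to a rotation and unit scalars. So Proposition \ref{P:growth} and induction show that every germ of a section of $\Ecal^{(i)}$ is $O(L^C)$, and that $\MM_t\leq L^{C_1}$ on the whole neck of $\Ecal^{(i)}$, for some $C_1$. For the locally free family $\Ecal^{(m)}$ we use any exponent, since all are admissible.

For $i\geq1$, apply Proposition \ref{P:neck} to $\Ecal^{(i)}$ with $\Lambda=L^{C_1}$. This gives (1) as soon as $C>TC_1$. For $i=m$, the scales not covered in this way are handled by monotonicity, since the density is already zero. For $i=0$ the sections are bounded, so $\MM_t(\lambda)\leq C(\log1/\lambda)^{C_1}$. We can then take $\Lambda=(\log1/\lambda)^{C_1+1}$, and the only upper restriction on $\lambda$ is that it tend to zero.

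Across $I_i$, the function $\Theta_t$ increases from $k(W^{(i)})+o(1)$ to $k(W^{(i-1)})+o(1)$. If the two multiplicities agree, all limits have constant density ratio. Otherwise choose $\lambda\in I_i$ at which $\Theta_t$ takes a fixed intermediate value outside $k_0\ZZ$. By Lemma \ref{L:density}, no limit at this scale is a cone. This proves (2).

\subsection{Proof of Part (3) of Theorem \ref{T:main}}
If the first $i$ cones have polystable reflexive hulls, Proposition \ref{P:growth} shows that the metrics on $\Ecal^{(1)},\dots,\Ecal^{(i)}$ are bounded near every point of $\CC^n$. On the first $i$ necks $\MM_t$ is bounded, so in Proposition \ref{P:neck} we may let $\Lambda\to\infty$ as slowly as we like. On the next neck we argue as for $i=0$ above. This gives the assertion about the scales. Lemma \ref{L:cycle}(2) identifies the limits under $x=t^{\alpha_i}y$. The last assertion follows by induction from the next proposition.

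\begin{prop}\label{P:converge}
If $(H_t)$ is convergent and $W^{**}$ is polystable, then the metrics on the rescaled family $\Ecal'$ are convergent near every point of $\CC^n$.
\end{prop}
\begin{proof}
Let $h_t^\lambda$ be the Gram matrix of $s^\lambda$, and let $h_0^\lambda$ be its limit as $t\to0$. The functions $\log|\ee|_{H_t}$ are bounded and harmonic, hence equicontinuous. So they converge locally uniformly, and we may normalize the limit to vanish at the origin.

By a \emph{neck limit} we mean an $L^1_{\rm loc}$ limit of $h_t^\lambda$ with $\lambda\to0$ and $\lambda/|t|^\alpha\to\infty$. By Proposition \ref{P:growth} and Lemma \ref{L:cycle}(2), every such sequence has a convergent subsequence, and the limit is the Gram matrix of $\sigma$ for a HYM metric on $W^{**}$ with $|\ee_0|=1$. By Proposition \ref{P:neck}, this is a cone metric.

We claim that there is only one neck limit. By a diagonal argument, $h_0^\rho$ tends to a neck limit $h_C$ along some sequence of dyadic $\rho\to0$. Use the corresponding cone metric $H_C$ to define $K$ and $\NN_t$. Summing \eqref{e:recursion} gives, for dyadic $\lambda\in[\,|t|^\alpha,\rho]$,
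$$
\NN_t(\lambda)\leq\NN_t(\rho)+C\rho^{\delta b}+C(|t|^\alpha/\lambda)^{\delta b}.
$$
If first $t\to0$ and then $\rho\to0$, then $\NN_t(\rho)\to r^{\kappa/2}$ by dominated convergence. Every neck limit $H$ is invariant under dilations, so it is attained along dyadic scales. Hence
$$
\fint_{B_1}\tr(H_C^{-1}H)^{\kappa/2}\leq r^{\kappa/2}.
$$
Since $\det(H_C^{-1}H)=1$, the inequality of arithmetic and geometric means forces $H=H_C$.

Now let $H$ be a limiting metric on $F^{**}$. It has $|\ee|=1$. For $\rho\geq1$, let $h^\rho$ be the Gram matrix of the sections $\rho^{-w_j}s'_j(\rho y)$. By Proposition \ref{P:growth}, the claim, and the rotation invariance of cone metrics,
\begin{equation}\label{e:asymptotic}
\sup_{B_1}|h^\rho|\leq C,\qquad h^\rho\to h_C\ \text{ in }L^1(B_1)\text{ as }\rho\to\infty.
\end{equation}
These properties determine $H$. Indeed, let $H'$ be another admissible HYM metric with $|\ee|=1$ which satisfies \eqref{e:asymptotic}. Then $u=\log(\tr(H^{-1}H')/r)$ is nonnegative and subharmonic on $\CC^n$, and $u(\rho\,\cdot)\to0$ in measure on $B_1$. Choose $I$ with $g_I\neq0$. Computing in the frame $(s'_j)_{j\in I}$ gives
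$$
u(\rho y)\leq C-2\log\big|\rho^{-w_I}f'_I(\rho y,0)\big|\qquad\text{on }B_1.
$$
The polynomials on the right have bounded degree and tend to $g_I$, so the right side is bounded in $L^2(B_1)$. Thus the mean of $u$ over $B_\rho$ tends to zero. By subharmonicity $u=0$, and $H=H'$.
\end{proof}

This finishes the proof of Theorem \ref{T:main}.

\section{Bubbling over surfaces}\label{S:surf}
In this section $n=2$, and we prove Theorem \ref{T:surf}. Every semistable cone now has reflexive hull $S^{\oplus r}$, which is polystable, and has integer degrees.

The root of the tree is the germ $\Ecal$. The children of a vertex $v$ are the germs of its rescaled family at the finitely many points where its algebraic bubble $F_v$ is not locally free. Composing the translations and rescalings from the root down to $F_v$ gives the substitution $x=x_v(t)+t^{\alpha_v}y$.

Let $W_v$ be the tangent cone of the central fiber of $v$. The filtration extends $F_v$ to a torsion free sheaf $\bar F_v$ on $\PP^2$, whose restriction to the line at infinity is the trivial bundle $\underline{W_v}$. Put $\Bcal_v=\bar F_v^{**}$. The sheaf $\bar F_v$ has a resolution with the same degrees as that of $W_v$, so $c_2(\bar F_v)=k(W_v)$. The multiplicity of the tangent cone of $F_v$ at a point is the length of $F_v^{**}/F_v$ there. Hence
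\begin{equation}\label{e:charge}
k(W_v)=c_2(\Bcal_v)+\sum_{v'\text{ child of }v}k(W_{v'}).
\end{equation}

\begin{lem}
The tree is finite.
\end{lem}
\begin{proof}
Otherwise it has an infinite branch. By Corollary \ref{C:chain}, at all but finitely many of its steps $F$ is singular at a single point $y_0\neq0$. At such a step the exponent $p/q$ is in lowest terms. By homogeneity of $D^{\rm in}$, the singular set of $F$ is invariant under multiplication by $q$-th roots of unity. Hence $q=1$. If $t^\ell\in(f_I)$, then \eqref{e:wI} and \eqref{e:fprime} give $t^{\ell-1}\in(f'_I)$. After finitely many steps this ideal is the unit ideal and the family is locally free, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surf}]
(1) By Proposition \ref{P:converge} and induction along the tree, the metrics converge at every vertex. By Lemma \ref{L:cycle}, the limit lives on $F_v^{**}$ and its blow-up points are the children of $v$. The cone metric $H_C$ in \eqref{e:asymptotic} is a constant metric on the trivial bundle at infinity. By Donaldson's theorem \cite{D84}, $\Bcal_v$ has a continuous metric which is HYM on $\CC^2$, defines an instanton, and restricts to $H_C$ at infinity. This metric satisfies \eqref{e:asymptotic}, so it is the limit.

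(2) Summing \eqref{e:charge} gives the first assertion. By Lemma \ref{L:cycle}, the instantons at the vertices therefore carry all the energy which concentrates at the origin. Call two sequences of rescalings equivalent if their scales are comparable and their centers differ by at most a multiple of the scale. Distinct vertices are inequivalent. For pairwise inequivalent rescalings, the energies of the limiting connections are carried by asymptotically disjoint regions. So a rescaling with a non-flat limit is equivalent, along a subsequence, to that of a vertex.

(3) A vertex with maximal exponent has no children. The convergence there is smooth, and the limit is not flat by \eqref{e:charge}. On the other hand, rescaling about a point of maximal curvature at the scale $(\sup|F_{A_t}|)^{-1/2}$ gives a smooth non-flat limit. By (2) this rescaling is equivalent to that of a vertex, whose exponent must be maximal. So the limit in (3) is the largest value of $\sup|F|$ among the instantons with maximal exponent.
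\end{proof}

\begin{rmk}
The constant metric $H_C$ at a vertex is the value, at the corresponding point, of the limiting metric of its parent. So all the instantons are determined by the germ $\Ecal$ and a single Hermitian inner product, the value at the origin of the limiting metric on $\Ecal_0^{**}$.
\end{rmk}

\section{Examples}
We write $\coker(h_1,\dots,h_N)$ for the cokernel of the map $\Ocal\to\Ocal^{\oplus N}$ with these entries. In Example \ref{E:surf} and Proposition \ref{P:log}, the letters $x,y,z$ denote scalar coordinates.

\begin{exam}\label{E:surf}
Let $\Ecal=\coker(x,y,t^\ell)$ over $\CC^2$. The generators have degrees $1,1,0$ and the relation has degree $2$. At $\alpha=\ell/2$ we obtain the locally free sheaf $\coker(x,y,1)$, which is not isomorphic to $W$. So this exponent is critical, and for convergent metrics an instanton of charge one appears at the scale $|t|^{\ell/2}$. This explains why the family is fertile in the sense of \cite{C25} only for $\ell=2$.

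Next let $\Ecal=\coker(x,y^2+t^\ell,yt^2)$ with $\ell\geq3$, which is also considered in \cite{C25}. The entries have degrees $1,2,3$. We find $\alpha_1=1$ and
$$
\Ecal^{(1)}=\coker(x,y^2+t^{\ell-2},y)\cong\coker(x,y,t^{\ell-2}).
$$
So there are two instantons of charge one, at the scales $|t|$ and $|t|^{\ell/2}$. The tree does not depend on $\ell$, but the curvature grows like $|t|^{-\ell}$.
\end{exam}

\begin{exam}
Let $\Ecal=\coker(x_1,\dots,x_n,t)$ with $n\geq3$. Then $W$ is the sum of $S$ and the cone over the tangent bundle of $\PP^{n-1}$, so it is polystable. The first $n$ generators have degree $1/(n-1)$ and the last has degree $0$. Thus
$$
k(W)=\frac n{2(n-1)},\qquad\alpha_1=\frac{n-1}n,\qquad m=1.
$$
For bounded metrics, the limits at the scale $|t|^{(n-1)/n}$ are smooth non-flat HYM connections on the trivial bundle over $\CC^n$.
\end{exam}

Finally, we show that the logarithms in Theorem \ref{T:main} are needed. Let
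$$
\Ecal=\coker(x,y,z^2,t)
$$
over the Euclidean unit ball of $\CC^3$. The generators $s_1,\dots,s_4$ have degrees $1,1,0,0$, and $W$ is an extension of the ideal $(x,y)$ by $S^{\oplus2}=\langle\sigma_3,\sigma_4\rangle$. So $\TT(W)$ is flat, with the $z$-axis as blow-up cycle. This is the kind of tangent cone found by Chen and Sun and studied in \cite{C26}. We have $m=1$ and $\alpha_1=1/2$, and $F^{(1)}$ is locally free.

Let $H_t$ solve the Dirichlet problem \cite{D92} with the quotient metric as boundary value, conformally normalized so that $|\ee|=1$. By the maximum principle, $|\ee|=1$ everywhere and the $s_j$ are bounded. Away from the origin the interior estimate \cite[Proposition 1]{BS} bounds the curvature, and then Stokes' theorem bounds the energy on $B_{1/2}$. So $(H_t)$ is bounded. Define the curvature scale $\lambda_t$ by $\lambda_t^2\sup_{B_{\lambda_t}}|F_{A_t}|=1$.

\begin{prop}\label{P:log}
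Every limit at scale $\lambda_t$ is a bubble, and
$$
|t|^{1/2}L^{-C}\leq\lambda_t\leq C|t|^{1/2}L^{-1/8}.
$$
In particular, the convergence at the scale $|t|^{1/2}$ is not smooth, although the algebraic bubble is locally free.
\end{prop}
\begin{proof}
By Theorem \ref{T:main}(1), $\lambda_t=o(|t|^{1/4})$. A limit at scale $\lambda_t$ has density zero at the origin. If it were a cone, the rescaled curvature would tend to zero locally uniformly, contrary to the definition of $\lambda_t$. So it is a bubble, and the lower bound follows from Theorem \ref{T:main}(1).

Let $\xi$ be the section of $\Ecal^*$ with values $y,-x,0,0$ on the $s_j$. Up to sign it corresponds to $s_3\wedge s_4$ under $\ee$, so $|\xi|=|s_3\wedge s_4|$. Off the $z$-axis its kernel is spanned by $s_3$ and $s_4$. There, let $\zeta$ be the smooth section orthogonal to the kernel with $\xi(\zeta)=1$, and write $\bar\partial\zeta=\beta s_3+\beta's_4$. Wedging with the bounded section $s_4$ gives $|\bar\partial\zeta|\geq c|\beta||\xi|$. The curvature formula for the quotient line bundle gives $\Delta\log|\xi|^2=c|\bar\partial\zeta|^2|\xi|^2$. Hence
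\begin{equation}\label{e:xi}
\Delta|\xi|^2\geq c|\beta|^2|\xi|^6.
\end{equation}
Put $\rho^2=|x|^2+|y|^2$. Comparing $\zeta$ with $(\bar ys_1-\bar xs_2)/\rho^2$ shows that
$$
\beta=z^2\rho^{-4}(\bar y\,d\bar x-\bar x\,d\bar y)+\bar\partial\varphi
$$
for some function $\varphi$. So the integral of $\beta\wedge dx\wedge dy$ over each sphere on which $\rho$ and $z$ are constant has modulus $4\pi^2|z|^2$. Let $\Omega_\lambda$ be the set where $\rho$ and $|z|$ lie in $[\lambda/4,\lambda/2]$. By the Cauchy--Schwarz inequality, $\int_{\Omega_\lambda}|\beta|^2\geq c\lambda^4$.

Let $u(\lambda)$ be the mean of $|\xi|^2$ over $\partial B_\lambda$, and let $|t|^{1/4}\leq\lambda\leq|t|^{1/8}$. By Proposition \ref{P:neck}, the normalized sections $s_3\wedge s_4$ subconverge at these scales to sections of degree zero of a flat bundle, which are parallel. So $|\xi|^2\geq u(\lambda)/2$ on $\Omega_\lambda$ for small $t$. Integrating \eqref{e:xi} gives
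$$
\lambda u'(\lambda)=c\lambda^{-4}\int_{B_\lambda}\Delta|\xi|^2\geq c\,u(\lambda)^3.
$$
Therefore $u(|t|^{1/4})\leq CL^{-1/2}$, and $|\xi|\leq CL^{-1/4}$ on $B_{\lambda_t}$. On this ball the curvature is at most $\lambda_t^{-2}$, so interior estimates give
$$
|\nabla\xi|(0)\leq CL^{-1/4}\lambda_t^{-1},\qquad|\nabla s_4|(0)\leq C\lambda_t^{-1}.
$$
At the origin $\xi=0$, $(\nabla_x\xi)(s_2)=-1$ and $\nabla_ys_4=-s_2/t$. Hence $(\nabla_x\xi)(\nabla_ys_4)=1/t$, and so $\lambda_t^2\leq C|t|L^{-1/4}$.
\end{proof}

\end{document}
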